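\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ram}{Ram}

\title[Symmetric differentials and canonical degrees]{Symmetric differentials, Higgs bundles, and the canonical degree of curves on singular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bruin, Thomas and V\'arilly-Alvarado bounded from below the number of symmetric differentials on the resolution of a surface with du Val singularities. For a surface with $\ell$ nodes, their bound constrains curves of low genus when $c_1^2-c_2+\frac89\ell>0$. We assemble the symmetric powers of the cotangent bundle into one Higgs bundle and show that $3c_1^2-c_2+\frac89\ell>0$ is enough. Under this condition we bound the canonical degree of every curve by a linear function of its genus, with an explicit slope and an effective constant term. For $c_1^2\geq 2c_2$ we reach the slope $2+\varepsilon$ predicted by Vojta, which is optimal when $c_1^2=2c_2$. On Barth's sextic we obtain $\deg C\leq 8g+O(1)$.

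We also sharpen the lower bound itself, by a term for each smooth rational curve on the surface.
\end{abstract}

\maketitle

\section{Introduction}

A projective surface is \emph{algebraically quasi-hyperbolic} when only finitely many of its curves have geometric genus at most $1$. Bogomolov~\cite{Bog} proved this for surfaces of general type with $c_1^2>c_2$ by producing symmetric differentials. Bogomolov and De Oliveira~\cite{BO} saw that nodes produce more of them; see also~\cite{RR}. For the minimal resolution $\tau\colon Y\to X$ of a surface of general type with du Val singularities, Bruin, Thomas and V\'arilly-Alvarado~\cite[Theorem~1.4]{BTV} proved that
\begin{equation}\label{E:BTV}
h^0(Y,S^m\Omega^1_Y)\geq \chi(Y,S^m\Omega^1_Y)+\sum_{s}\chi^1(s,m)\qquad(m\geq3),
\end{equation}
where $\chi^1(s,m)=\dim (R^1\tau_*S^m\Omega^1_Y)_s$. They computed the local term of a node, and it was computed for all $A_r$ singularities in~\cite{ADW,BIX}. For $\ell$ nodes, \eqref{E:BTV} gives quasi-hyperbolicity when $c_1^2-c_2+\frac89\ell>0$. This condition fails for Barth's sextic and for the cuboid surface.

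The qualitative question has been overtaken by recent preprints. In~\cite{EC}, quasi-hyperbolicity of every surface of general type is deduced from an inequality due to OpenAI. Sato has announced the list of curves of genus at most $1$ on the cuboid surface (see~\cite{As}). We therefore claim no novelty for finiteness statements. We know the inequality of OpenAI only through~\cite{EC}; we do not use it, and we have not compared constants with it.

Our subject is the quantitative question: for which \emph{slopes} $A$ is there a constant $B$ with
\begin{equation}\label{E:slope}
K_Y\cdot C\leq A\,(2g-2)+B
\end{equation}
for all curves $C\subset Y$, where $g$ is the geometric genus of $C$? A conjecture attributed to Vojta (see~\cite{CR}) says that every $A>2$ works. Shimura curves show that no smaller slope works on all surfaces~\cite{ACG}. The best explicit result that we know is due to Miyaoka~\cite{Mi08}. It requires $c_1^2>c_2$ and gives the slope
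\begin{equation}\label{E:Miyaoka}
\frac{3}{2-\sqrt{2(3\sigma-1)}},\qquad \sigma=c_2/c_1^2 .
\end{equation}

\subsection{Contributions}
We strengthen the method of~\cite{BTV} in two ways. The main one replaces $c_1^2$ by $3c_1^2$ in the criterion coming from~\eqref{E:BTV}, and replaces finiteness by an inequality~\eqref{E:slope} with a slope that is optimal in the two locally symmetric cases. No improvement of~\eqref{E:BTV} alone could achieve this, because the result covers smooth surfaces in $\PP^3$, which have no symmetric differentials~\cite{Sa}. The second, more elementary, adds new terms to the right side of~\eqref{E:BTV}.

\subsection{Set-up}\label{ss:setup}
Throughout, $X$ is a complex projective surface with du Val singularities and ample canonical class, and $\tau\colon Y\to X$ is its minimal resolution, with reduced exceptional divisor $E$. Every minimal surface of general type is such a $Y$. We write $K=K_Y$ and $\Omega=\Omega^1_Y$, and $c_1^2,c_2$ are the Chern numbers of $Y$. Curves are reduced and irreducible. We fix a very ample divisor $H$ on $Y$ such that $H-K$ and $H-E$ are nef.

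Let $\chi^1_r(m)$ be the local term of an $A_r$ singularity. It is an explicit quasi-polynomial in $m$ with constant leading coefficient~\cite{BTV,ADW,BIX}. Put
\[
\gamma_r=6\lim_{m\to\infty}\chi^1_r(m)/m^3,\qquad\text{so that }\gamma_1=\tfrac89 .
\]
Partition the components of $E$ into chains, of lengths $r_1,\dots,r_k$. An $A_r$ singularity gives one chain, and a $D_r$ or $E_r$ singularity gives a chain of length $r-1$ and a chain of length $1$. Define
\[
\gamma=3c_1^2-c_2+\sum_{i=1}^k\gamma_{r_i}.
\]
If the singularities of $X$ are $\ell$ nodes, then $\gamma=3c_1^2-c_2+\frac89\ell$.

\subsection{Canonical degrees of curves}

\begin{theorem}\label{T:main}
Let $0<\delta<2/3$ satisfy $(8\delta-6\delta^2)\,c_1^2<\gamma$. Then every curve $C\subset Y$ of geometric genus $g$ satisfies
\[
K\cdot C\leq\frac{2g-2}{\delta}+B,
\]
where $B$ is effectively computable from $\delta$, $c_1^2$, $c_2$, $H^2$ and the $r_i$.
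\end{theorem}

Thus, for $0<\gamma\leq\frac83c_1^2$, inequality~\eqref{E:slope} holds with every slope larger than
\[
A(Y)=\frac{3}{2-\sqrt{4-3\gamma/(2c_1^2)}} .
\]
When $E=0$ this equals $3/\big(2-\sqrt{(3\sigma-1)/2}\big)$. So the square root in~\eqref{E:Miyaoka} is halved, and the range grows from $\sigma<1$ to $\sigma<3$.

\begin{cor}\label{C:Vojta}
If $\gamma\geq\frac52c_1^2$, for example if $c_1^2\geq2c_2$, then~\eqref{E:slope} holds for every $A>2$. There are surfaces with $c_1^2=2c_2$ on which it fails for every $A<2$.
\end{cor}

The slope~\eqref{E:Miyaoka} is at most $2$ only for $c_1^2\geq\frac83c_2$, and equals $3$ when $c_1^2=2c_2$. For $\gamma>\frac52c_1^2$ our slope is less than $2$, so it cannot follow from any slope valid for all surfaces.

\begin{cor}\label{C:Barth}
There is an effectively computable $B$ such that every curve $C$ of geometric genus $g$ on a sextic surface in $\PP^3$ with $65$ nodes, such as Barth's, satisfies $\deg C\leq 8(g-1)+B$.
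\end{cor}

Further examples are in \S\ref{S:applications}.

\subsection{Dimensions of spaces of symmetric differentials}
The authors of~\cite{BTV} expected that~\eqref{E:BTV} could be improved by bounding $h^1(X,\tau_*S^m\Omega)$ from below. Rational curves on $X$ give such a bound.

\begin{theorem}\label{T:h0}
Let $\Gamma_1,\dots,\Gamma_l\subset Y$ be distinct smooth rational curves with $e_j=K\cdot\Gamma_j>0$. Let $0\leq t_j\leq m$ be integers with $\sum t_je_j<(\frac m2-1)c_1^2$. Then
\[
h^0(Y,S^m\Omega)\geq\chi(Y,S^m\Omega)+\sum_s\chi^1(s,m)+\sum_{j}\frac{t_j(t_j+1)}{6}\big(6m-3-2(e_j+3)(t_j-1)\big).
\]
\end{theorem}

Taking all $t_j=0$ gives~\eqref{E:BTV}. Taking $t_j\approx2m/(e_j+3)$ adds $\frac43m^3/(e_j+3)^2+O(m^2)$ for each curve. Curves that contract to quotient singularities are already accounted for in~\cite{ADW}. Here the $\Gamma_j$ may meet each other and $E$ in any way.

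\subsection{The method and its limits}
We do not look for a section of $S^n\Omega$ to prove Theorem~\ref{T:main}. We use the Higgs bundle $\bigoplus_{m\leq n}S^m\Omega\otimes K^{n-m}$, modified along $E$. A curve of large degree and small genus defines a parabolic structure on it that violates the Bogomolov--Gieseker inequality. The parabolic bundle is then unstable, and the Higgs field forces a destabilizing subsheaf to yield a first order differential equation of bounded degree for the curve.

The case $n=1$ is in essence Miyaoka's orbibundle~\cite{Mi08}, seen through Simpson's proof of the Miyaoka--Yau inequality~\cite{Si}. Modifying a semistable bundle along a curve is the idea of Bogomolov's restriction theorem (see~\cite{La}). The gain here comes from letting $n$ grow while the quotient along the curve keeps rank one. For solutions of a first order equation we use an inequality of Lu--Miyaoka type~\cite{LM}, as Xie and Zhao do in~\cite{XZ}.

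We fall short of Vojta's conjecture in general. Our slope exceeds $2$ when $\gamma<\frac52c_1^2$, and Theorem~\ref{T:main} is empty when $\gamma\leq0$. The constant $B$ is also far too large to list the rational curves on Barth's sextic.

\section{Global symmetric differentials}

The degree of a sheaf on $Y$ is $\deg\cF=c_1(\cF)\cdot K$, and $\mu(\cF)$ is the corresponding slope. The bundle $\Omega$ is semistable~\cite{En}. Hence $S^m\Omega$ is semistable of slope $mK^2/2$.

Let $\xi$ be the tautological class on the bundle $\PP(\Omega)$ of tangent directions. Effective divisors of class $m\xi+M$ correspond to sections of $S^m\Omega\otimes M$. The tangent directions of a curve $C\subset Y$ define its lift $\hat C\subset\PP(\Omega)$.

\begin{lemma}\label{L:generated}
Let $\tau'$ be either $\tau$ or the contraction of one of the chains in \S\ref{ss:setup}. Let $\cG$ be the image of $\tau'^*\tau'_*S^m\Omega\to S^m\Omega$. Then $S^m\Omega/\cG$ is supported on the exceptional locus of $\tau'$, and $\chi(S^m\Omega/\cG)=-h^0(R^1\tau'_*S^m\Omega)$.
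\end{lemma}

\begin{proof}
Locally on the base, $\cG$ is a quotient of a trivial bundle. The singularities are rational and the fibres have dimension at most one, so $R^1\tau'_*\cG=0$. Also $\tau'_*\cG=\tau'_*S^m\Omega$. The long exact sequence shows that $S^m\Omega/\cG$ has no sections and that its $\mathrm H^1$ is the space of sections of $R^1\tau'_*S^m\Omega$.
\end{proof}

\begin{lemma}\label{L:intersect}
Let $\cF_i\subset\cF$ be finitely many subsheaves. Suppose that the quotients $\cF/\cF_i$ are supported on divisors, no two of which have a common component. Then $\chi(\cF/\bigcap\cF_i)\leq\sum\chi(\cF/\cF_i)$.
\end{lemma}

\begin{proof}
The injection $\cF/\bigcap\cF_i\to\bigoplus\cF/\cF_i$ has a cokernel of finite length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:h0}]
Let $I_j$ be the ideal of $\hat\Gamma_j$, and let $\cF_j\subset S^m\Omega$ be the direct image of $I_j^{t_j}(m\xi)$. In coordinates with $\Gamma_j=\{y=0\}$ we have $I_j=(y,dy/dx)$, so $\cF_j$ is spanned by the forms $y^{\max(t_j-b,0)}dx^{m-b}dy^b$. Hence $S^m\Omega/\cF_j$ has a filtration with graded pieces $S^a(I_j/I_j^2)(m\xi)$ for $0\leq a<t_j$.

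The bundle $I_j/I_j^2$ on $\hat\Gamma_j\simeq\PP^1$ is an extension of line bundles of degrees $e_j+2$ and $e_j+4$, and $\xi\cdot\hat\Gamma_j=-2$. Therefore
\[
\chi(S^m\Omega/\cF_j)=\sum_{a<t_j}(a+1)\big((e_j+3)a-2m+1\big),
\]
which is the negative of the $j$-th term in the theorem.

Let $\cG$ be as in Lemma~\ref{L:generated} for $\tau$, and put $\cF=\cG\cap\bigcap\cF_j$. By the two lemmas, $\chi(\cF)$ is at least the asserted bound. For large $c$, the sheaf $\cF$ contains $S^m\Omega(-\sum t_j\Gamma_j-cE)$, which has the same rank and is semistable of slope greater than $K^2$. So $\operatorname{Hom}(\cF,K)=0$. By Serre duality $h^2(\cF)=0$, and $h^0(S^m\Omega)\geq h^0(\cF)\geq\chi(\cF)$.
\end{proof}

\section{A Higgs bundle of symmetric differentials}\label{S:Higgs}

A \emph{logarithmic Higgs bundle} on $(Y,E)$ is a vector bundle $W$ with commuting endomorphisms $\theta_v$ that depend $\cO_Y$-linearly on $v\in T_Y(-\log E)$. A \emph{Higgs subsheaf} is a subsheaf preserved by all $\theta_v$. Stability and semistability are tested on Higgs subsheaves.

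Let $\cG_{m,i}\subset S^m\Omega$ be the sheaf of Lemma~\ref{L:generated} for the $i$-th chain. Let $W_m$ be the reflexive hull of $\bigcap_i\cG_{m,i}$. It is locally free and equals $S^m\Omega$ outside $E$. For $n\geq1$ put
\[
W=\bigoplus_{m=0}^nW_m\otimes K^{n-m},\qquad R=\operatorname{rank}W=\tbinom{n+2}{2}.
\]
Outside $E$, define $\theta_v\colon S^m\Omega\otimes K^{j}\to S^{m+1}\Omega\otimes K^{j-1}$ for $j\geq1$ by
\[
\theta_v(w\otimes\omega^{j})=(w\cdot\iota_v\omega)\otimes\omega^{j-1},
\]
where $\omega$ is a local generator of $K$. Let $\theta_v$ be zero on $W_n$.

\begin{proposition}\label{P:W}
The pair $(W,\theta)$ is a semistable logarithmic Higgs bundle on $(Y,E)$ of slope $\frac23nK^2$. Moreover
\begin{equation}\label{E:ch2}
2\ch_2(W)\geq R\Big(\frac49n^2c_1^2-\frac{n(n+3)}{18}(3c_2-c_1^2)\Big)+2\sum_{m=0}^n\sum_{i=1}^k\chi^1_{r_i}(m),
\end{equation}
and the right side is $Rn^2\big(\gamma/6+o(1)\big)$ as $n\to\infty$.
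\end{proposition}

\begin{proof}
The $\theta_v$ commute. It suffices to check that they preserve $W$ at general points of $E$. An analytic neighbourhood of the $i$-th chain is isomorphic to a neighbourhood of the exceptional locus in the toric resolution of an $A_{r_i}$ singularity. On it $K$ has a generator $\omega$, and the vector fields $v$ of the torus generate $T_Y(-\log E)$ at general points of the chain. For these $v$, the form $\iota_v\omega$ is holomorphic on the whole neighbourhood. So multiplication by it maps $\cG_{m,i}$ into $\cG_{m+1,i}$.

Since $K\cdot E=0$, the $m$-th summand of $W$ is semistable of slope $(n-m/2)K^2$. Averaging with weights $m+1$ gives $\mu(W)=\frac23nK^2$.

Let $U\subset W$ be a Higgs subsheaf. Filter $W$ by the sums of the summands of index at least $m$, and let $U_m\subset W_m\otimes K^{n-m}$ be the induced graded pieces of $U$, of ranks $\rho_m$. At the generic point, $\bigoplus U_m$ is a homogeneous ideal in a truncated polynomial ring in two variables. So $\rho_{m+1}\geq\rho_m+1$ whenever $\rho_m>0$ and $m<n$, and $\rho_m/(m+1)$ is nondecreasing. We have
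\begin{equation}\label{E:Um}
\deg U_m\leq\rho_m(n-m/2)K^2 ,
\end{equation}
and $n-m/2$ is decreasing. Chebyshev's sum inequality gives $\mu(U)\leq\mu(W)$.

The first term on the right of~\eqref{E:ch2} is $2\ch_2(S^n(\Omega\oplus K))$, by the splitting principle. For a sheaf $\cF$ supported on $E$, Riemann--Roch gives $\ch_2(\cF\otimes K^j)=\chi(\cF)$. Lemmas~\ref{L:generated} and~\ref{L:intersect} give $\chi(S^m\Omega/W_m)\leq-\sum_i\chi^1_{r_i}(m)$. This proves~\eqref{E:ch2}. The asymptotic formula follows from $R\sim n^2/2$ and $\sum_{m\leq n}\chi_r^1(m)\sim\gamma_rn^4/24$.
\end{proof}

Let $C\not\subset E$ be a curve with normalization $\nu\colon\tilde C\to Y$. Projecting to the last summand and pulling back forms gives a nonzero map
\begin{equation}\label{E:q}
q\colon\nu^*W\to\nu^*S^n\Omega\to K_{\tilde C}^{\,n}.
\end{equation}
If $v$ is tangent to $C$, then $q\circ\theta_v=0$, because $\omega(v,v)=0$.

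\begin{lemma}\label{L:web}
Suppose that $q$ vanishes on a nonzero Higgs subsheaf $U\subset W$ with $\deg U\geq0$. Then $\hat C$ lies on an effective divisor of class $m\xi+M$ with $m\leq R$ and $M\cdot K\leq R(n+1)K^2$.
\end{lemma}

\begin{proof}
With the notation of the last proof, $U_n=U\cap W_n$ has rank $\rho\geq1$. By~\eqref{E:Um} and $\deg U\geq0$ we have $\deg U_n\geq-RnK^2$.

The Wronskian of $\rho$ binary forms of degree $n$ is a map
\[
\textstyle\bigwedge^\rho S^n\Omega\to S^{m}\Omega\otimes K^{\binom\rho2},\qquad m=\rho(n+1-\rho).
\]
It is nonzero on linearly independent forms, and it vanishes at any common zero of the forms. Restricting it to $\det U_n$ gives a nonzero section of $S^m\Omega\otimes M$ with $M=\binom\rho2K-c_1(U_n)$. All sections of $U_n$ vanish on the tangent directions of $C$, so this section vanishes on $\hat C$.
\end{proof}

\section{Restricting Higgs bundles to singular curves}

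Let $D$ be a simple normal crossings divisor on a smooth projective surface $V$. The \emph{root stack} of order $N$ of $(V,D)$ is obtained by extracting an $N$-th root of each component of $D$. Near a smooth point of $D=\{x=0\}$ it is the quotient by $\mu_N$ of the chart with coordinates $(z,y)$, where $z^N=x$. Its logarithmic forms are those of $(V,D)$. Vector bundles on it are the parabolic bundles on $(V,D)$ with weights in $\frac1N\mathbb Z$, and the two notions of Chern character agree~\cite{IS}.

\begin{theorem}[Mochizuki {\cite[Theorem 6.5]{Mo}}]\label{T:BG}
A logarithmic Higgs bundle $W'$ on such a root stack that is slope stable with respect to an ample class on $V$ satisfies $2\operatorname{rank}(W')\ch_2(W')\leq c_1(W')^2$.
\end{theorem}

For a curve $C$, let $\kappa$ be the sum over all its branches of the multiplicity minus one.

\begin{proposition}\label{P:restrict}
Let $(W,\theta)$ be a semistable logarithmic Higgs bundle of rank $R$ on $(Y,E)$, and let $C$ be a curve with $K\cdot C>0$. Let $q\colon\nu^*W\to Q$ be a nonzero map to a line bundle on $\tilde C$ such that $q\circ\theta_v=0$ for $v$ tangent to $C$. For an integer $N\geq1$ put
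\[
\alpha=1/N,\qquad\lambda=\mu(W)-\alpha\,(K\cdot C)/R .
\]
Suppose that $q$ vanishes on no nonzero saturated Higgs subsheaf of slope at least $\lambda$. Then
\begin{equation}\label{E:restrict}
2\ch_2(W)\leq\frac{R\lambda^2}{K^2}+2\alpha\deg Q+\alpha^2\big(K\cdot C+2+3E\cdot C+3\kappa\big).
\end{equation}
\end{proposition}

The important feature is that the $\delta$-invariant of $C$, which may be quadratic in the degree, does not appear.

\begin{proof}
\emph{Step 1: resolving $C$.}
Start with $(Y_0,D_0,C_0)=(Y,E,C)$. As long as $D_i+C_i$ is not a simple normal crossings divisor, blow up a point $p\in C_i$ where this fails. Let $C_{i+1}$ be the strict transform of $C_i$. Let $D_{i+1}$ be the reduced union of the preimage of $D_i$ and the new exceptional curve. The process ends with some $(Y_f,D_f,C_f)$.

Say that $p$ has \emph{type} $0$, $1$ or $2$ according to the number of components of $D_i$ through it. Let $m_p$ be the multiplicity of $C_i$ at $p$. Put $n_p=m_p$ for type $0$, and let $n_p$ be the local intersection number $(C_i\cdot D_i)_p$ for type $1$. We claim that
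\begin{equation}\label{E:types}
\sum_{\text{type }2}m_p\leq E\cdot C+\kappa,\qquad
\sum_{\text{type }1}(n_p-m_p)\leq2\sum_{\text{type }2}m_p .
\end{equation}
Blowing up $p$ changes $D_i\cdot C_i$ by $m_p$, $0$ or $-m_p$ for the three types. The final value $D_f\cdot C_f$ is at least the number of branches of $C$ at points of type $0$. This gives the first inequality.

For $p$ of type $1$, Noether's formula writes $n_p-m_p$ as the sum of $m_{p'}$ over the later centres $p'$ above $p$ on the strict transforms of the same component of $D_i$. These have type $2$. A point of type $2$ lies on two components, so it occurs for at most two points $p$. This gives the second inequality.

\emph{Step 2: modifications at the points.}
Let $\cY_i$ be the root stack of order $N$ of $(Y_i,D_i)$. The blow-ups lift to morphisms $\phi\colon\cY_{i+1}\to\cY_i$. We construct logarithmic Higgs bundles $W^i$ on $\cY_i$, with $W^0$ the pull-back of $W$ and $W^{i+1}\subset\phi^*W^i$. Let $Q^i$ be the image of $W^i$ under $q$. It is a line bundle on the normalization of the preimage of $C_i$ in $\cY_i$, and $\deg Q^0\leq\deg Q$.

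If the centre $p$ has type $2$, put $W^{i+1}=\phi^*W^i$.

Otherwise choose a chart of $\cY_i$ at $p$. For type $1$ it has coordinates $(z,y)$ with $z^N=x$ and $D_i=\{x=0\}$; for type $0$ it is a neighbourhood of $p$ in $Y_i$. Let $\fm$ be the maximal ideal of the origin. Regard $Q^i$ as a sheaf on the chart by direct image, and let $M_p$ be the image of
\[
W^i/\fm W^i\to Q^i/\fm Q^i .
\]
For type $1$ this is a representation of $\mu_N$. We have $\dim M_p\leq n_p$. Indeed, $Q^i/zQ^i$ has length $n_p$ for type $1$, and $Q^i/\fm Q^i$ has length $m_p$ for type $0$.

Let $\mathcal D\subset\cY_{i+1}$ be the reduced divisor over the new exceptional curve, so that $\mathcal D^2=-\alpha^2$. The ideal $\fm$ pulls back into $\cO(-\mathcal D)$. Hence $M_p$ pulls back to a quotient bundle of $\phi^*W^i|_{\mathcal D}$ of degree zero. Let $W^{i+1}$ be the kernel of the map from $\phi^*W^i$ to this quotient. It is locally free, and
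\begin{equation}\label{E:point}
2\ch_2(W^{i+1})\geq2\ch_2(W^i)-\alpha^2n_p,\qquad\deg Q^{i+1}\leq\deg Q^i-\alpha m_p .
\end{equation}
The second inequality holds because $q(W^{i+1})\subset\fm Q^i+Q^i(-\mathcal D)=Q^i(-\mathcal D)$.

We check that the Higgs field preserves $W^{i+1}$. A regular $1$-form at $p$ pulls back to a logarithmic form that vanishes along $\mathcal D$. This settles type $0$. For type $1$ write $\theta=\theta_1\,dx/x+\theta_2\,dy$; only $\theta_1$ matters. On a branch of the curve in the chart, with parameter $t$, the hypothesis on $q$ reads
\[
(q\circ\theta_1)\,\frac{t}{x}\frac{dx}{dt}+(q\circ\theta_2)\,t\frac{dy}{dt}=0 .
\]
The first coefficient is a unit and the second is divisible by $y$. So $q(\theta_1W^i)\subset\fm Q^i$, and $\theta_1$ maps $\phi^*W^i$ into $W^{i+1}$.

\emph{Step 3: modification along the curve.}
Let $\cY$ be the root stack of order $N$ of $(Y_f,D_f+C_f)$, and let $\mathcal C$ be the reduced divisor over $C_f$. Let $W'$ be the kernel of the surjection from the pull-back of $W^f$ to that of $Q^f$ on $\mathcal C$. It is again a logarithmic Higgs bundle. Indeed, if $C_f=\{y=0\}$, then $dy$ vanishes along $\mathcal C$ as a logarithmic form, and $q$ kills the tangential component of $\theta$. We have
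\[
2\ch_2(W')=2\ch_2(W^f)-2\alpha\deg Q^f+\alpha^2C_f^2,\qquad C_f^2=2g-2-K\cdot C-\sum_pm_p .
\]
By~\eqref{E:point}, a point of type $0$ or $1$ contributes at least $\alpha^2(-n_p+2m_p-m_p)$ to the right side of the first formula. A point of type $2$ contributes $-\alpha^2m_p$. With~\eqref{E:types} we obtain
\begin{equation}\label{E:Wprime}
2\ch_2(W')\geq2\ch_2(W)-2\alpha\deg Q-\alpha^2\big(K\cdot C+2+3E\cdot C+3\kappa\big).
\end{equation}

\emph{Step 4: stability.}
Measure degrees on $\cY$ against the pull-back of $K$. Modifications along exceptional curves do not change degrees, so $\mu(W')=\lambda$. Let $U'\subset W'$ be a saturated Higgs subsheaf of rank $\rho$ with $0<\rho<R$. Let $U\subset W$ be the saturated subsheaf with the same generic fibre. If $q$ does not vanish on $U$, then $\deg U'=\deg U-\alpha K\cdot C$, so
\[
\mu(U')\leq\mu(W)-\alpha\,(K\cdot C)/\rho<\lambda .
\]
If $q$ vanishes on $U$, then $\mu(U')=\mu(U)<\lambda$ by hypothesis.

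These slopes lie in a discrete set, and the slopes of subsheaves of $W'$ against a fixed ample class $A$ on $Y_f$ are bounded above. Hence $W'$ is stable with respect to the ample class $K+\varepsilon A$ for small rational $\varepsilon>0$. Theorem~\ref{T:BG} and the Hodge index theorem give
\[
2\ch_2(W')\leq c_1(W')^2/R\leq R\lambda^2/K^2 .
\]
Together with~\eqref{E:Wprime}, this proves~\eqref{E:restrict}.
\end{proof}

\section{Integral curves of symmetric differentials}

We use the following form of the Miyaoka--Yau inequality.

\begin{theorem}[Miyaoka {\cite[Remark 4.18]{Mi84}}, {\cite[\S4]{Mi08}}]\label{T:Miyaoka}
Let $\Lambda$ be a normal crossings divisor on a smooth projective surface, and let $\cE\subset\Omega^1(\log\Lambda)$ be a locally free subsheaf of rank two with $\Q$-effective determinant. Then $c_1(\cE)^2\leq3c_2(\cE)$.
\end{theorem}

The next lemma follows the method of~\cite{Mi08}. For $\alpha=1$ compare~\cite{LM}, and for smooth curves see~\cite{Mi08}.

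\begin{lemma}\label{L:few}
Let $S$ be a smooth projective surface of general type, and let $C\subset S$ be a curve of geometric genus $g$ with $t$ singular points. For every rational $\alpha\in(0,1]$,
\[
(2-\alpha)K_S\cdot C\leq(3-\alpha)(2g-2)+\frac{3c_2(S)-K_S^2}{\alpha}+\alpha t .
\]
\end{lemma}

\begin{proof}
Take the minimal embedded resolution of $C$, with strict transform $C'$ and reduced exceptional divisor $G$. We omit pull-backs from the notation. For each centre $p$, let $E_p$ be the total transform of its exceptional curve and $m_p\geq1$ the multiplicity of the curve at $p$. As before, $p$ has type $0$, $1$ or $2$ according to the number of exceptional curves through it. Put
\[
F=\sum_{\text{type }0}E_p,\qquad Z=C'+\sum_{\text{type }1}E_p,\qquad\text{so that}\qquad G=F-\sum_{\text{type }2}E_p .
\]
Let $b=G\cdot C'$ be the number of branches of $C$ at its singular points. Then $F\cdot C'=b+\kappa$, so $\sum_{\text{type }2}m_p=\kappa$. Using adjunction for $C'$, we find
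\begin{equation}\label{E:numbers}
G\cdot Z=b,\qquad G^2\geq-t-\kappa,\qquad Z^2\geq2g-2-K_S\cdot C-b-2\kappa .
\end{equation}

Put $\cE_1=\Omega^1(\log(C'+G))(-F)$, so that $c_1(\cE_1)=K_S+Z$. At a point above a singular point of $C$, some coordinate $x$ of $S$ generates $\cO(-F)$, and $dx/x$ has a nonzero residue. It follows that the pull-back $\cE_0$ of $\Omega^1_S$ lies in $\cE_1$, and that the inclusion is nonzero on every fibre. So there are local frames with $\cE_0=\langle e_1,e_2\rangle$ and $\cE_1=\langle e_1,e_2/z\rangle$, where $z$ is an equation of $Z$.

Pass to a Kawamata cover on which $\alpha Z$ and $\alpha G$ are integral, and divide all intersection numbers by its degree. Put
\[
\cE_\alpha=\cE_1\cap\cE_0(\alpha Z)=\langle e_1,e_2/z^\alpha\rangle .
\]
This is an elementary transformation of $\cE_0$ along $\alpha Z$, with $c_1(\cE_\alpha)=K_S+\alpha Z$. Its second Chern class is an affine function of $\alpha$. At $\alpha=1$ it equals
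\[
e(S\setminus C)-F\cdot Z-F^2=\big(c_2(S)+2g-2+b-t\big)-(b+\kappa)+t .
\]
So $c_2(\cE_\alpha)=c_2(S)+\alpha(2g-2-\kappa)$.

Since $\alpha G\leq F$, Theorem~\ref{T:Miyaoka} applies to $\cE_\alpha(\alpha G)$. It gives
\[
0\leq3c_2(S)-K_S^2+3\alpha(2g-2-\kappa)-2\alpha K_S\cdot C-\alpha^2(G^2+G\cdot Z+Z^2).
\]
Insert~\eqref{E:numbers} and discard the resulting term $-3\alpha(1-\alpha)\kappa$.
\end{proof}

The bundle $\Omega(2H)$ is globally generated, so $L=\xi+3H$ is very ample on $\PP(\Omega)$. Put $c=2(K\cdot H)/K^2$. By Siu's bigness criterion $cK-H$ is pseudo-effective, so
\begin{equation}\label{E:Siu}
H\cdot P\leq c\,K\cdot P\qquad\text{for every nef class }P .
\end{equation}

\begin{proposition}\label{P:web}
Let $\varepsilon>0$. Suppose that $\hat C$ lies on an effective divisor of class $m\xi+M$ with $m\leq a$ and $M\cdot K\leq a$. Then
\[
K\cdot C\leq(\tfrac32+\varepsilon)\max(2g-2,0)+B_1,
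\]
where $B_1$ is effectively computable from $\varepsilon$, $a$, $c_1^2$, $c_2$ and $H^2$.
\end{proposition}

\begin{proof}
By semistability, each component of the divisor, of class $m'\xi+M'$, has $m'K^2/2+M'\cdot K\geq0$. So, after enlarging $a$, we may replace the divisor by a component $S_0$ that contains $\hat C$. If $m=0$, then $M$ is the class of $C$ and we are done. Assume $m>0$.

The section defining $S_0$ is nonzero on every curve of $Y$. Since $T_Y(K+2H)=\Omega(2H)$ is globally generated, $S^m\Omega$ is a subbundle of a sum of copies of $\cO(m(K+2H))$. Hence $M+m(K+2H)$ is nef, and~\eqref{E:Siu} bounds $M\cdot H$ from above. This bounds the degree
\[
d=L^2\cdot S_0=m(c_1^2-c_2+6K\cdot H+9H^2)+M\cdot(K+6H).
\]

Let $S\to S_0$ be a resolution that is an isomorphism over the smooth locus, and let $\pi\colon S\to Y$ be the induced generically finite map. A general hyperplane section of $S_0$ is an integral curve of degree $d$. So $L\cdot K_S\leq d^2$, and the curves in the singular locus of $S_0$ have degree at most $d^2$.

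We have $K\cdot C\leq H\cdot C\leq L\cdot\hat C$. We may therefore assume that $\hat C$ is not in the singular locus, so that its strict transform $C_S$ is birational to $C$. The ramification divisor $\Ram$ of $\pi$ has $L\cdot\Ram\leq L\cdot K_S\leq d^2$. So we may also assume that $C_S\not\subset\Ram$.

The surface $S$ is of general type. Let $f\colon S\to S'$ be the map to its minimal model, and write $K'=K_{S'}$. The divisor $\Ram-K_{S/S'}$ is linearly equivalent to $f^*K'-\pi^*K$, so it is effective by the negativity lemma. Hence $C'=f(C_S)$ is a curve birational to $C$, and $K\cdot C\leq K'\cdot C'$. The Hodge index theorem and Noether's inequality give
\[
L\cdot f^*K'\leq d^2,\qquad K'^2\leq d^3,\qquad c_2(S')\leq5d^3+36 .
\]

The composite $\pi^*K\otimes\cO(-\xi)\to\pi^*\Omega\to\Omega^1_S$ defines a foliation on $S$ that leaves $C_S$ invariant. Let $\cN$ be the normal bundle of the induced foliation on $S'$. Then
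\[
-K'^2/2\leq\cN\cdot K'\leq(\xi-\pi^*K)\cdot f^*K'\leq d^2,
\]
where the first inequality is the semistability of $\Omega^1_{S'}$. By the Hodge index theorem $\cN^2\leq d^6$. The foliation on $S'$ therefore has at most
\[
c_2(\Omega^1_{S'}\otimes\cN)=c_2(S')+\cN\cdot K'+\cN^2\leq d^6+5d^3+d^2+36
\]
singular points. The invariant curve $C'$ is smooth outside these points. Apply Lemma~\ref{L:few} to $C'\subset S'$, with $\alpha$ so small that $(3-\alpha)/(2-\alpha)\leq\frac32+\varepsilon$.
\end{proof}

\section{Bounding the canonical degree}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The hypothesis says that $\gamma/6>(\frac43\delta-\delta^2)K^2$. By Proposition~\ref{P:W} we can compute an $n$ for which the Higgs bundle $W$ of \S\ref{S:Higgs} satisfies
\begin{equation}\label{E:choice}
2\ch_2(W)\geq Rn^2\big(\tfrac43\delta-\delta^2\big)K^2+1 .
\end{equation}
Implied constants below are effectively computable from the data in the theorem.

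Since $2g-2\geq-2$, we need only consider curves with $K\cdot C$ large and $2g-2\leq\delta\,K\cdot C$. For such a curve $C+3K$ is nef, by adjunction. So~\eqref{E:Siu} gives $E\cdot C\leq H\cdot C=O(K\cdot C)$. The Hurwitz formula for a general projection to $\PP^1$ gives $\kappa\leq2g-2+2H\cdot C=O(K\cdot C)$.

Put
\[
\beta=Rn\big(\tfrac23-\delta\big)K^2,\qquad N=\lceil(K\cdot C)/\beta\rceil,\qquad\alpha=1/N .
\]
Then $\alpha K\cdot C\leq\beta$ and $\alpha K\cdot C=\beta+O(1/K\cdot C)$. The number $\lambda$ of Proposition~\ref{P:restrict} is thus positive and equal to $\delta nK^2+O(1/K\cdot C)$.

Take for $q$ the map~\eqref{E:q}, so that $\deg Q=n(2g-2)\leq n\delta\,K\cdot C$. The right side of~\eqref{E:restrict} is at most
\[
Rn^2\delta^2K^2+2n\delta\beta+O(1/K\cdot C)=Rn^2\big(\tfrac43\delta-\delta^2\big)K^2+O(1/K\cdot C).
\]
For large $K\cdot C$ this contradicts~\eqref{E:choice}. So the last hypothesis of Proposition~\ref{P:restrict} fails: $q$ vanishes on a nonzero Higgs subsheaf of positive degree. Lemma~\ref{L:web} and Proposition~\ref{P:web}, with $\frac32+\varepsilon=1/\delta$, complete the proof.
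\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Vojta}]
We have $8\delta-6\delta^2<\frac52$ for $0<\delta<\frac12$, which gives the first claim.

For the second we recall the example of~\cite{ACG}. Let $T$ be the quotient of the disc by a cocompact torsion-free arithmetic lattice, and let $Y=T\times T$. Then $c_1^2=2c_2$. Hecke correspondences give curves $C\subset Y$ of unbounded degree whose normalizations are \'etale over both factors. They satisfy $K\cdot C=2(2g-2)$.
\end{proof}

For a ball quotient we have $A(Y)=\frac32$, as in~\eqref{E:Miyaoka}. This slope is attained by totally geodesic curves.

\section{Applications to complete intersections and nodal surfaces}\label{S:applications}

\subsection{Complete intersections}
Let $X$ be a complete intersection of general type of multidegree $(d_1,d_2,\dots)$, with all $d_i\geq2$. Put $a_i=d_i-1$ and $e=\sum a_i-3$. Then
\[
3c_1^2-c_2=\tfrac12\deg(X)\Big(5e^2-2e-3-\sum a_i^2\Big).
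\]
This is positive, so that Theorem~\ref{T:main} applies with no singularities at all, except for the multidegrees
\[
(5),\ (6),\ (7),\ (2,4),\ (2,5),\ (3,3),\ (3,4),\ (2,2,3),\ (2,2,2,2).
\]
For $(7)$ and $(3,4)$ a single singular point suffices. For four quadrics $37$ nodes suffice, where~\cite{BTV} needs $73$.

\subsection{Nodal surfaces in $\PP^3$}
A surface of degree $d\geq5$ with $\ell$ nodes has $\gamma>0$ exactly when
\[
\ell>\tfrac94\,d(d-3)(7-d).
\]
The corresponding condition in~\cite{BTV} is $\ell>\frac94d(2d-5)$. The table gives the slopes for the surfaces studied there and for a smooth octic, rounded up.
\[
\begin{array}{l|c|c|c|c|c}
\text{surface}&c_1^2&c_2&\ell&\gamma&A(Y)\\ \hline
\text{Barth's sextic}&24&108&65&196/9&7.99\\
\text{cuboids}&16&80&48&32/3&11.2\\
\text{Barth's decic}&360&660&345&2180/3&2.96\\
\text{Sarti's surface}&768&1224&600&4840/3&2.79\\
\text{magic squares}&576&768&256&10688/9&2.87\\
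\text{smooth octic}&128&304&0&80&12
\end{array}
\]

\begin{proof}[Proof of Corollary~\ref{C:Barth}]
Here $\gamma/c_1^2=49/54$, while $8\delta-6\delta^2=29/32$ for $\delta=1/8$. So Theorem~\ref{T:main} applies with this $\delta$, and $K\cdot C=2\deg C$. If $h$ is the hyperplane class, then $6h-E$ is very ample on $Y$ and $5h-E$ is nef, as one sees from the partial derivatives of the equation. So we may take $H=2(6h-E)$ for all these surfaces.
\end{proof}

Finally we apply Theorem~\ref{T:h0} to Barth's decic~\cite{Ba}. Its equation has the form $l_1\cdots l_{10}=w^2Q_1^2Q_2^2$, with concentric spheres $Q_1,Q_2$ and ten planes $l_i$ through their centre. It therefore contains $10$ lines, with $e_j=6$, and $20$ smooth conics, with $e_j=12$. The choice $t_j=\lfloor2m/(e_j+3)\rfloor$ has $\sum t_je_j<46m$, so it is allowed for large $m$. The coefficient of $m^3$ in the lower bound for $h^0(Y,S^m\Omega)$ rises from the value $\frac{10}9$ given by~\eqref{E:BTV} to $\frac{10}9+\frac{40}{243}+\frac{16}{135}>1.39$.

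\end{document}
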